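\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,mathrsfs,hyperref}

\newcommand{\cc}{\mathbb{C}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\vv}{\mathbb{V}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\uu}{\mathfrak{u}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\defi}[1]{\textsf{#1}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ques}[thm]{Question}

\title{Stability of Isotypic Bundles of Galois Covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

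\begin{document}

\begin{abstract}
Let \(Y\) be any nonsingular projective complex curve of genus \(h\), and let \(\rho\) be an irreducible \(r\)-dimensional representation of a finite group \(G\). We prove that, in every component of the Hurwitz space of \(G\)-covers of \(Y\), the general cover has stable \(\rho\)-isotypic bundle if \(h\geq 64^r\). The same holds for all \(h\geq 2\) if each inertia class occurs often enough. The proof in large genus applies to arbitrary local systems, and shows that an integral variation of Hodge structure of small rank cannot degenerate at a very general point of \(Y\).
\end{abstract}

\maketitle

\section{Introduction}

Let \(\alpha\colon X\to Y\) be a Galois cover of nonsingular, connected, projective complex curves with group \(G\), and let \(h\) be the genus of \(Y\). Given a representation \(\rho\colon G\to\GL(V)\) of dimension \(r\), the equivariant functions from \(X\) to \(V\) form a vector bundle
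\[E_\rho(\alpha)=(V\otimes\alpha_*\O_X)^G\]
of rank \(r\) on \(Y\). For irreducible \(\rho\), we call \(E_\rho(\alpha)\) an \defi{isotypic bundle}; the algebra \(\alpha_*\O_X\) is a direct sum of such bundles. The dual of the Tschirnhausen bundle of a degree \(n\) cover is obtained from its Galois closure and the standard representation of \(\mathfrak S_n\).

Coskun, Larson and Vogt \cite{clv} proved that the Tschirnhausen bundle of a general primitive cover is semistable for \(h=1\) and stable for \(h\geq 2\). They point out that for other groups and representations, semistability is open in small genus and stability is open in every genus. We study this problem in the following strong form, in which the base curve is not allowed to vary.

\begin{ques}\label{ques}
Fix \(Y\), an irreducible representation \(\rho\), and an irreducible component \(\mathscr H\) of the Hurwitz space of connected \(G\)-covers of \(Y\). Is \(E_\rho(\alpha)\) stable for general \(\alpha\in\mathscr H\)?
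\end{ques}

Here a bundle \(E\) is \defi{stable} if each nonzero proper subbundle has smaller \defi{slope} \(\mu=\deg/\operatorname{rk}\) than \(E\), and \defi{semistable} if none has larger slope. We write \(\mu_{\max}(E)\) for the largest slope of a nonzero subbundle.

\subsection*{Galois covers}
Each of the \(b\) branch points of \(\alpha\) determines a conjugacy class in \(G\), its \defi{inertia class}. Let \(G_0\) be the subgroup generated by these classes, and let \(e\) be the exponent of the abelianization of \(G_0\). Let \(m\) be the least number of times that one of the inertia classes occurs, with \(m=\infty\) if \(b=0\). These data are constant on \(\mathscr H\). Our main theorem, proved in Sections \ref{sec-large} and \ref{sec-many}, is as follows.

\begin{thm}\label{thm-main}
Let \(Y\) be any curve of genus \(h\geq1\), let \(\rho\) be an irreducible representation of \(G\) of dimension \(r\), and let \(\alpha\) be general in any component \(\mathscr H\).
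\begin{enumerate}
\item\label{one} If \(h\geq 64^r\), then \(E_\rho(\alpha)\) is stable.
\item\label{two} If \(h\geq r^2\) and \(m\geq 2r^2\), then \(E_\rho(\alpha)\) is stable.
\item\label{three} If \(m\geq 3er^4\), then \(E_\rho(\alpha)\) is semistable, and it is stable if \(h\geq 2\).
\end{enumerate}
\end{thm}

Part \eqref{one} makes no assumption on \(G\) or on the branching. It applies, for instance, when there is a single branch point, so that \(\mathscr H\) is a curve. The standard representation of a transitive permutation group is irreducible exactly when the group is doubly transitive, and a reducible representation gives a decomposable bundle. We therefore obtain a complete answer for Tschirnhausen bundles in large genus.

\begin{cor}
Let \(n\geq2\), and let \(Y\) be any curve of genus at least \(64^{n-1}\). Consider any component of the space of connected degree \(n\) covers of \(Y\) with prescribed ramification profiles. Its general member has stable Tschirnhausen bundle if and only if the monodromy group is doubly transitive.
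\end{cor}

\begin{rem}
Theorem \ref{thm-main} makes no claim when \(h\) and \(m\) are both small. We do not expect its bounds to be sharp.
\end{rem}

\subsection*{Local systems}
The bundle \(E_\rho(\alpha)\) is the Deligne extension of a local system with finite monodromy, and moving the branch points is an isomonodromic deformation (see \S\ref{sub-move}). Finiteness of the monodromy plays no role in the main step of our proof.

\begin{thm}\label{thm-local}
Let \(Y\) be any curve of genus \(h\geq 64^r\), and let \(\vv\) be a complex local system of rank \(r\) on \(Y\smallsetminus\{p_1,\dots,p_b\}\). Suppose that the normal subgroup of the monodromy group generated by the local monodromies acts irreducibly. Then the Deligne extension of \(\vv\) is stable after an analytically general small displacement of the points \(p_i\) in \(Y\).
\end{thm}

In Section \ref{sec-hodge}, we give an application to Hodge theory.

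\begin{thm}\label{thm-hodge}
Let \(Y\) be any curve of genus \(h\geq 64^{r^2}\), and let \(\Sigma\subset Y\) be any finite set. For all but countably many \(p\in Y\smallsetminus\Sigma\), the following holds. In every polarizable \(\zz\)-variation of Hodge structure of rank \(r\) on \(Y\smallsetminus(\Sigma\cup\{p\})\), the conjugates of the local monodromy at \(p\) generate a finite group.
\end{thm}

In particular, for such \(p\), every abelian scheme of relative dimension \(r/2\) over \(Y\smallsetminus(\Sigma\cup\{p\})\) has potentially good reduction at \(p\), however large \(\Sigma\) is.

\begin{rem}
The Kodaira--Parshin construction shows that the rank must be restricted. For any \(p\), the primitive triple covers simply branched at \(p\) and at a variable point \(y\) give a variation on \(Y\smallsetminus\{p\}\). Its local monodromy has infinite order, since some of these covers acquire a nonseparating node as \(y\) tends to \(p\).
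\end{rem}

\subsection*{Strategy}
Suppose that a destabilizing subbundle persists while one puncture \(t\) moves. For each \(z\in Y\), its fiber at \(z\) traces out a curve in a Grassmannian. The Pl\"ucker coordinates of this curve satisfy a linear differential equation in \(t\). We show that the normalized coefficients of this equation have bounded degree as functions of \(z\). On a curve of large genus, such functions cannot separate general points, so the equation at \(z\) equals the equation at some \(z'\neq z\). A small loop of \(t\) around \(z\) does nothing at \(z'\), while at \(z\) it applies the local monodromy. Hence the subbundle is invariant under the local monodromy, which leads to a contradiction. In smaller genus, we instead count the conditions imposed by the many branch points.

\subsection*{History and related work}
For simply branched covers of a fixed curve with many branch points, Deopurkar and Patel \cite{dp} proved that the general Tschirnhausen bundle is stable. The theorem of \cite{clv} allows any number of simple branch points, and its proof degenerates the base curve. Stability in the parabolic sense is a different property, which requires no deformation; see \cite{ms,bkp}.

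The closest earlier work is that of Landesman and Litt \cite{ll}, which builds on and corrects \cite{bhh}. They deform the whole pointed curve \((Y,p_1,\dots,p_b)\) to a general one. They prove that an irreducible flat bundle of rank less than \(2\sqrt{h+1}\) then becomes semistable, and that an integral variation of such rank on an analytically very general pointed curve has finite monodromy. See also \cite{heu,rc} on isomonodromy and stability. The rank bound in \cite{ll} is much better than ours, but it uses the \(3h-3\) moduli of \(Y\), which are not available in Question \ref{ques}.

The use of Clifford's theorem in \S\ref{sub-cliff} is modeled on \cite{ll}, and the residue computation in Proposition \ref{prop-nil} is a form of Laumon's theorem that the global nilpotent cone is isotropic \cite{laumon}. The normal form in Section \ref{sec-large} comes from classical projective differential geometry \cite{wil}.

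\section{Preliminaries}
\noindent
This section sets up the deformation and records two lemmas.

\subsection{Moving the punctures}\label{sub-move}
Let \(\vv\) be a local system of rank \(r\) on \(Y\smallsetminus\{p_1,\dots,p_b\}\). Choose disjoint coordinate discs \(\Delta_i\ni p_i\), and set \(S=\prod\Delta_i\). For \(t=(t_1,\dots,t_b)\in S\), the points \(t_i\) sweep out disjoint divisors \(\Gamma_i\subset Y\times S\). Since \(S\) is contractible, \(\vv\) extends uniquely to the complement \(\mathcal U\) of these divisors. Let \((E,\nabla)\) be its \defi{Deligne extension} to \(Y\times S\) \cite{del70}. Over \(\Delta_i\times S\), it has a \defi{standard frame} in which
\[\nabla=d+A_i\,d\log(z-t_i).\]
Here \(z\) is the coordinate on \(\Delta_i\), and \(A_i\) is a constant matrix in Jordan form whose eigenvalues have real part in \([0,1)\). We write \(E_t\) for the restriction to \(Y\times\{t\}\).

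Let \(D_l=\nabla_{\partial/\partial t_l}\colon E\to E(\Gamma_l)\). In the standard frames,
\begin{equation}\label{eq-D}
D_l=\frac{\partial}{\partial t_l}-\frac{A_l}{z-t_l}\ \text{ near }\Gamma_l,\qquad D_l=\frac{\partial}{\partial t_l}\ \text{ near }\Gamma_i\text{ for }i\neq l.
\end{equation}
This operator also acts on tensor constructions in \(E\), and on their twists by \(\omega_Y\).

To \defi{shrink} \(S\) is to replace it by a smaller polydisc, which need not contain the original point. Subbundles of the \(E_t\) are parameterized by countably many relative Quot spaces, proper over \(S\), and spaces of sections form vector bundles over dense open sets. Thus, if every \(E_t\) has a subbundle or a section of one of the kinds considered below, Baire's theorem and generic smoothness let us choose it holomorphically in \(t\) after shrinking. The locus where \(E_t\) is not (semi)stable is closed analytic in \(S\), and the corresponding locus in \(\mathscr H\) is Zariski closed. So in Theorems \ref{thm-main} and \ref{thm-local} it suffices to find one good \(t\).

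Let \(N_l\) be the normal subgroup of the monodromy group generated by the loop around \(\Gamma_l\). Call a subbundle \defi{\(N_l\)-invariant} if its fibers over \(\mathcal U\) are. On the universal cover of \(\mathcal U\), a subbundle is an equivariant holomorphic map to a Grassmannian. By the identity theorem, it is therefore \(N_l\)-invariant as soon as the local monodromy preserves its fibers over some open subset of \((\Delta_l\times S)\smallsetminus\Gamma_l\).

\subsection{Degrees}
Theorem \ref{thm-hodge} requires parabolic degrees, and we treat these together with ordinary degrees. Give each vector \(v_j\) of a standard frame a weight \(\lambda_j\). In the \defi{ordinary} case \(\lambda_j=0\), and in the \defi{parabolic} case \(\lambda_j\) is the real part of the corresponding eigenvalue of \(A_i\). For a meromorphic section, set
\[\ord_{\Gamma_i}\Big(\sum f_jv_j\Big)=\min_j\,(\ord_{\Gamma_i}f_j+\lambda_j).\]
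Weights add in tensor and exterior powers. Along other prime divisors we use the usual order. A nonzero meromorphic section \(w\) then has a divisor \(\dv(w)\) with real coefficients, and the same definitions apply on each \(Y\times\{t\}\). The degree of a subbundle of \(E_t\) is the degree of the divisor of a meromorphic generator of its determinant. By the residue theorem, \(E_t\) has parabolic degree zero.

In both cases, tensor products preserve semistability and polystability \cite{ns,ms,simpson}. In particular,
\begin{equation}\label{eq-wedge}
\mu_{\max}\big(\textstyle\bigwedge^kE_t\big)\leq k\,\mu_{\max}(E_t).
\end{equation}
Degrees are ordinary unless we say otherwise.

\subsection{Subbundles invariant under inertia}\label{sub-cover}
Let \(\alpha\) be a \(G\)-cover and let \(\rho\) be irreducible. For \(c\in G\), let \(A_c\) be the logarithm determined by \(\exp(2\pi iA_c)=\rho(c)\) with eigenvalues in \([0,1)\). It is a polynomial in \(\rho(c)\), and is Hermitian for a \(G\)-invariant inner product on \(V\).

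The cover extends to a family \(\mathcal X\to Y\times S\). Choose a ramification point \(x_l(t)\) over \(t_l\), of index \(n_l\), and a coordinate \(u\) there with \(z-t_l=u^{n_l}\). Let \(c_l\) be the element of the stabilizer that multiplies \(u\) by \(e^{2\pi i/n_l}\). Near \(x_l\), the equivariant functions are \(u^{n_lA_{c_l}}v(z,t)\) with \(v\) holomorphic. Thus the isotypic bundles of this family form the bundle \(E\) of \S\ref{sub-move}, with \(A_l=A_{c_l}\), and the groups \(N_l\) generate \(\rho(G_0)\).

\begin{lem}\label{lem-inv}
Let \(F\subset E_\rho(\alpha)\) be a nonzero proper subbundle whose fibers away from the branch points are \(G_0\)-invariant. Then \(\mu(F)<\mu(E_\rho(\alpha))\).
\end{lem}

\begin{proof}
Let \(k\) be the rank of \(F\), and let \(\tilde F\) be the saturation of \(\alpha^*F\) in \(V\otimes\O_X\). Then \(F\) is the sheaf of equivariant sections of \(\tilde F\). The local description above gives
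\[\deg F=\frac{\deg\tilde F}{|G|}-\sum_l\tr\big(A_l|_{\tilde F_{x_l}}\big),\qquad \deg E_\rho(\alpha)=-\sum_l\tr A_l.\]
The character of \(G_0\) on \(\tilde F_x\) is independent of \(x\), because \(X\) is connected. By equivariance, it is invariant under conjugation by \(G\). Since \(G\) permutes the isotypic components of \(V|_{G_0}\) transitively, this character is \(k/r\) times that of \(V\). Hence \(\mu(F)-\mu(E_\rho(\alpha))=\mu(\tilde F)/|G|\). A subbundle of a trivial bundle has negative degree unless it is constant, and a constant \(\tilde F\) would be a subrepresentation of \(V\).
\end{proof}

\subsection{Functions of small degree}
The Castelnuovo--Severi inequality \cite[Theorem 3.11.3]{sti} states that a function field generated by two subfields, of indices \(\nu,\nu'\) and genera \(\gamma,\gamma'\), has genus at most \(\nu\gamma+\nu'\gamma'+(\nu-1)(\nu'-1)\).

\begin{lem}\label{lem-cs}
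If the field \(\cc(Y)\) is generated by functions of degree at most \(\delta\), then \(h\leq(\delta-1)^2\).
\end{lem}

\begin{proof}
Choose finitely many nonconstant generators \(f_1,f_2,\dots\) of degree at most \(\delta\). Let \(\cc(f_1,\dots,f_i)\) have genus \(\gamma_i\) and index \(d_i\) in \(\cc(Y)\), and put \(\nu_i=d_i/d_{i+1}\). Then \(\gamma_{i+1}\leq\nu_i\gamma_i+(\nu_i-1)(\delta/d_{i+1}-1)\), so
\[d_{i+1}\gamma_{i+1}\leq d_i\gamma_i+(\nu_i-1)(\delta-1).\]
Sum over \(i\), using \(\gamma_1=0\) and \(\sum(\nu_i-1)\leq\prod\nu_i-1\leq\delta-1\).
\end{proof}

\section{Curves of large genus}\label{sec-large}

In this section, \(\vv\) is an arbitrary local system of rank \(r\), and degrees are either all ordinary or all parabolic.

\begin{prop}\label{prop-key}
Suppose \(h\geq 64^r\). Let \(F\subset E\) be a subbundle with \(\mu(F_t)=\mu_{\max}(E_t)\) for all \(t\in S\). Then \(F\) is \(N_l\)-invariant for each \(l\). For a given \(l\), it suffices that \(F\) be defined over a disc on which only \(t_l\) varies.
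\end{prop}

\begin{proof}
Fix all coordinates except \(t_l\), and write \(t,\Delta,\Gamma,D\) for \(t_l,\Delta_l,\Gamma_l,D_l\). The other divisors \(\Gamma_i\) now have the form \(\{\text{point}\}\times\Delta\). By the identity theorem, we are free to shrink \(\Delta\). Let \(k\) be the rank of \(F\), and choose a nonzero meromorphic section \(w\) of \(\det F\subset\bigwedge^kE\).

\smallskip\noindent\emph{Step 1: The differential equation.}
Let \(s\) be the largest integer for which
\[W=w\wedge Dw\wedge\dots\wedge D^{s-1}w\]
is a nonzero section of \(\bigwedge^s\bigwedge^kE\). Then \(s\leq\binom rk\leq2^r\). There is a unique operator
\[P=D^s+a_1D^{s-1}+\dots+a_s\]
that annihilates \(w\) and whose coefficients are meromorphic functions on \(Y\times\Delta\).

For any meromorphic function \(f\), the substitution \(D\mapsto D+f\) is an automorphism of the ring of such operators, and it changes \(a_1\) to \(a_1+sf\). So exactly one of these substitutions, namely \(f=-a_1/s\), brings \(P\) to the form
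\[P_0=D^s+q_2D^{s-2}+\dots+q_s.\]
Replacing \(w\) by \(gw\) changes \(P\) by the substitution with \(f=-Dg/g\). Hence the functions \(q_i\) do not depend on \(w\), and may be computed locally from any generator of \(\det F\). Each \(q_i\) is a universal polynomial in the \(D^ja_n\), homogeneous of weight \(i\) when \(D^ja_n\) has weight \(j+n\).

\smallskip\noindent\emph{Step 2: The coefficients have small degree on \(Y\).}
Consider the divisor
\[R=\dv(W)-s\dv(w)+\tbinom s2\Gamma.\]
It does not depend on \(w\), since replacing \(w\) by \(gw\) multiplies \(W\) by \(g^s\). Shrink \(\Delta\) so that \(\dv(w)\) and \(\dv(W)\) contain no fiber \(Y\times\{t\}\), and so that their formation commutes with restriction to fibers. On each fiber, \(W\) generates the determinant of a rank \(s\) subbundle of \(\bigwedge^kE_t\). By \eqref{eq-wedge} and our hypothesis, this subbundle has degree at most \(s\deg F_t\). Therefore
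\begin{equation}\label{eq-R}
\deg R_t\leq\tbinom s2.
\end{equation}

Now compute locally, with \(w\) a holomorphic generator of \(\det F\). By \eqref{eq-D}, we have \(\dv(D^jw)\geq\dv(w)-j\Gamma\). This shows that \(R\geq0\). By Cramer's rule, \(\pm a_nW\) is the wedge product of the \(D^jw\) with \(0\leq j\leq s\) and \(j\neq s-n\). Hence
\[\dv(a_n)\geq-R-n\Gamma\geq-nB,\qquad\text{where }B=R+\Gamma.\]
If a function \(f\) satisfies \(\dv(f)\geq-jB\), then \(\dv(Df)\geq-(j+1)B\). Indeed, \(D\) raises the order of a pole by at most one, and the only components of \(B\) that can have coefficient less than one are the \(\Gamma_i\) with \(i\neq l\), along which \(D\) does not raise it at all. We conclude that \(\dv(q_i)\geq-iB\). By \eqref{eq-R}, for every \(t\) the function \(q_i(\,\cdot\,,t)\in\cc(Y)\) has degree at most
\[s\left(\tbinom s2+1\right)\leq s^3\leq8^r.\]

By Lemma \ref{lem-cs}, these functions, for all \(i\) and \(t\) together, generate a proper subfield of \(\cc(Y)\). So they are all constant, or they all factor through one map of degree at least two from \(Y\) to another curve. In either case, for all but finitely many \(z\in\Delta\) there is a point \(z'\neq z\) of \(Y\) such that
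\begin{equation}\label{eq-same}
q_i(z,t)=q_i(z',t)\qquad\text{for all }i,\text{ as meromorphic functions of }t.
\end{equation}
Discarding finitely many more \(z\), we may assume that neither \(\{z\}\times\Delta\) nor \(\{z'\}\times\Delta\) is one of the \(\Gamma_i\) or a component of \(\dv(w)\) or \(\dv(W)\).

\smallskip\noindent\emph{Step 3: Comparing monodromy.}
Fix such \(z\) and \(z'\), and choose a disc \(U\subset\Delta\) that contains \(z\) but not \(z'\). Let \(t_0\in U\) be a general point. Near \(t_0\), trivialize \(\bigwedge^kE\) along \(\{z\}\times U\) by flat sections. Then \(w(z,t)\) becomes a vector-valued function of \(t\) whose values span a space \(\Lambda\) of dimension \(s\). Its coordinates in \(\Lambda\), multiplied by the common factor \(\exp(\frac1s\int a_1\,dt)\), form a basis of solutions of \(P_0\) at \(z\).

The same applies at \(z'\), with a space \(\Lambda'\). By \eqref{eq-same}, the two equations coincide. Hence there is a linear isomorphism \(M\colon\Lambda'\to\Lambda\) such that, for \(t\) near \(t_0\),
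\[[w(z,t)]=[Mw(z',t)]\]
as points of projective space. Continue this identity along a loop in \(U\) around \(t=z\). The disc \(\{z'\}\times U\) meets no \(\Gamma_i\), so the right side returns to itself. The left side is transformed by the local monodromy around \(\Gamma\). Thus the local monodromy preserves the fiber of \(F\) at \((z,t)\) for \(t\) near \(t_0\), and hence for all \(t\neq z\). This holds for all but finitely many \(z\in\Delta\), so \(F\) is \(N_l\)-invariant.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm-main}\eqref{one} and \ref{thm-local}]
Suppose that no \(E_t\) is stable. Then each \(E_t\) has a nonzero proper subbundle of slope \(\mu_{\max}(E_t)\). After shrinking \(S\), we may choose these to form a subbundle \(F\subset E\). By Proposition \ref{prop-key}, it is invariant under every \(N_l\). In Theorem \ref{thm-local}, this contradicts the irreducibility hypothesis. In Theorem \ref{thm-main}, it contradicts Lemma \ref{lem-inv}.
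\end{proof}

\section{Covers with many branch points}\label{sec-many}

We return to the notation of \S\ref{sub-cover} and prove the rest of Theorem \ref{thm-main}. A subbundle \(\mathcal S\) of \(E\) or \(\End E\) determines, after shrinking \(S\), a \(G\)-equivariant subbundle \(\tilde{\mathcal S}\) of \(V\otimes\O_{\mathcal X}\) or \(\End V\otimes\O_{\mathcal X}\) that agrees with the pullback of \(\mathcal S\) away from the ramification.

\begin{lem}\label{lem-flat}
Suppose \(D_l\mathcal S\subset\mathcal S(\Gamma_l)\). Then every Zariski closed condition satisfied by the subspaces \(\tilde{\mathcal S}_{x_l(t)}\) for all \(t\) is satisfied by all fibers of \(\tilde{\mathcal S}\). In particular, all fibers are invariant under \(c_l\) and its conjugates.
\end{lem}

\begin{proof}
For small \(u\), consider the path \(\tau\mapsto(\tau u,\ t_l+(1-\tau^{n_l})u^{n_l})\), \(0<\tau\leq1\), in the coordinates \((u,t_l)\). Both \(z\) and the other \(t_i\) are constant along it, so \(\tilde{\mathcal S}\) is constant too. Letting \(\tau\to0\), we see that each fiber near the section \(x_l\) equals a fiber on that section. The first claim follows because \(\mathcal X\) is connected. The fibers on \(x_l\) are \(c_l\)-invariant, and equivariance gives the statement for conjugates.
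\end{proof}

\subsection{Proof of Theorem \ref{thm-main}\eqref{two}}\label{sub-cliff}
We need the following count.

\begin{lem}\label{lem-cliff}
Let \(\mathcal W\) be a bundle on \(Y\) of rank \(n<h\) with \(\mu_{\max}(\mathcal W)\leq0\). There are at most \(2n\) points \(y\) with \(H^0(\mathcal W(y))\neq H^0(\mathcal W)\).
\end{lem}

\begin{proof}
Given \(a\) such points, choose for each a section with a pole there. These \(a\) independent sections generate a bundle \(\mathcal M\) of rank \(n'\leq n\). The quotient \(\mathcal M/(\mathcal M\cap\mathcal W)\) has length \(a\), so \(\deg\mathcal M\leq a\). A general choice of \(n'-1\) sections gives an exact sequence \(0\to\O_Y^{n'-1}\to\mathcal M\to\det\mathcal M\to0\). By Clifford's theorem and Riemann--Roch,
\[a\leq n'-1+\max(a/2+1,\ a-h+1).\]
Since \(n'<h\), this forces \(a\leq2n'\).
\end{proof}

Assume that \(h\geq r^2\) and \(m\geq2r^2\), and that no \(E_t\) is stable. After shrinking \(S\), we are in one of two cases.

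First suppose that every \(E_t\) is semistable and has a nonscalar endomorphism. Choose a holomorphically varying basis \(f_j\) for the traceless endomorphisms of \(E_t\). By Lemma \ref{lem-cliff}, at most \(2(r^2-1)\) indices \(l\) have the property that some \(D_lf_j\) has a pole. For any other \(l\), the sections \(D_lf_j\) are combinations of the \(f_j\) with coefficients holomorphic on \(S\). Solving a linear differential equation in \(t_l\), we obtain a basis annihilated by \(D_l\). For fixed \(z\in\Delta_l\), its members are single-valued flat sections over \(t_l\in\Delta_l\smallsetminus\{z\}\), so they commute with the local monodromy. By the identity theorem and equivariance, every endomorphism of \(E_t\) commutes with all conjugates of \(\rho(c_l)\).

Each inertia class contains such an index \(l\), so every endomorphism commutes with \(\rho(G_0)\). The image of a nonzero singular endomorphism is then a \(G_0\)-invariant proper subbundle of slope \(\mu(E_t)\). This contradicts Lemma \ref{lem-inv}.

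Now suppose that every \(E_t\) is unstable or simple. Then \(E_t\) has a nonzero proper subbundle \(F_t\) of maximal slope such that \(\mathcal W_t=F_t^\vee\otimes(E_t/F_t)\) has no sections. If \(E_t\) is unstable, take the maximal destabilizing subbundle. Otherwise, choose a stable subbundle of slope \(\mu(E_t)\), and take the largest subbundle that is an iterated extension of copies of it; this is proper because \(E_t\) is simple and not stable.

After shrinking, the \(F_t\) form a subbundle \(F\), and \(D_l\) induces a section \(\psi_l\) of \(\mathcal W(\Gamma_l)\). Since \(\mu_{\max}(\mathcal W_t)\leq0\), Lemma \ref{lem-cliff} at a general \(t\) shows that at most \(r^2/2\) of the \(\psi_l\) are nonzero. So each inertia class contains an index with \(\psi_l=0\). By Lemma \ref{lem-flat}, \(F\) is \(G_0\)-invariant, which again contradicts Lemma \ref{lem-inv}. \qed

\subsection{Nilpotent Higgs fields}
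By part \eqref{two}, we may assume in part \eqref{three} that \(h<r^2\). Let \(\hh\subset\End V\) be the Lie algebra generated by the \(A_c\), for \(c\) in the inertia classes. A subspace of \(V\) is \(\hh\)-invariant if and only if it is \(G_0\)-invariant. The generators are Hermitian, so \(\hh\) is closed under adjoints, and the form \(\tr(xy)\) is nondegenerate on \(\hh\). The resulting decomposition \(\End V=\hh\oplus\hh^\perp\) is preserved by \(G\) and by each \(\ad A_l\). It therefore induces a decomposition
\[\End E=\hh_E\oplus\hh_E^\perp,\]
which is preserved by the \(D_l\) and is the constant decomposition in each standard frame. By a \defi{Higgs field} on \(E_t\) we mean a section of \(\End E_t\otimes\omega_Y\).

\begin{prop}\label{prop-nil}
Suppose \(1\leq h<r^2\) and \(m\geq3er^4\). Then there is \(t\in S\) such that every nilpotent Higgs field on \(E_t\) lies in \(\hh_E^\perp\otimes\omega_Y\).
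\end{prop}

\begin{proof}
Otherwise, after shrinking, there is a holomorphic family \(\theta\) of nilpotent Higgs fields whose component \(\varphi\) in \(\hh_E\otimes\omega_Y\) is nonzero. We may assume that the kernels of the powers of \(\theta\) are subbundles. In a local frame adapted to this filtration, write \(D_l=\partial/\partial t_l+M\). The matrix \(M\) is well defined modulo endomorphisms that preserve the filtration. Hence \(\tr(\theta M)\) is a global meromorphic \(1\)-form on each \(Y\times\{t\}\), with at most a simple pole at \(t_l\). Its residue must vanish. Since \(A_l\in\hh\), we obtain, in the standard frame,
\begin{equation}\label{eq-orth}
\tr\big(A_l\,\varphi|_{\Gamma_l}\big)=0\qquad\text{for all }l.
\end{equation}
For a set of indices \(J\), put \(D_J=\prod_{j\in J}D_j\). The section \(D_J\varphi\) has at most simple poles, along the \(\Gamma_j\) with \(j\in J\). By \eqref{eq-D}, it satisfies \eqref{eq-orth} for all \(l\notin J\).

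For a set of indices \(I\), let \(\mathcal S_I\subset\hh_E\) be the saturated subsheaf generically spanned by the \(D_J\varphi\) with \(J\subset I\). Start with \(I=\varnothing\), and add one index at a time as long as the rank increases. We arrive at a set \(I\) and, after shrinking, a subbundle \(\mathcal S=\mathcal S_I\) of rank \(s\leq r^2\), such that \(|I|\leq s-1\) and \(D_l\mathcal S\subset\mathcal S(\Gamma_l)\) for all \(l\notin I\). The construction gives a generic basis of sections \(D_J\varphi\) whose \(i\)th member has \(|J|\leq i-1\). For general \(t\), these define a subsheaf \(\mathcal M\subset\mathcal S_t\) of full rank with
\begin{equation}\label{eq-lower}
\deg\mathcal M\geq-s(2h-2)-\tbinom s2.
\end{equation}
Each inertia class contains an index outside \(I\). By Lemma \ref{lem-flat}, all fibers of \(\tilde{\mathcal S}\) are \(G_0\)-invariant.

We next bound \(\deg\mathcal S_t\) from above. Let \(\sigma=\sum\sigma_a\) be the Pl\"ucker vector of \(\tilde{\mathcal S}_{x_l(t)}\), decomposed according to the eigenvalues \(a\) of \(\ad A_l\) on \(\bigwedge^s\hh\). Let \(\epsilon_l\) be the largest \(a\) with \(\sigma_a\neq0\). Near \(x_l\), the pullback of \(\hh_E\) is the lattice \(u^{n_l\ad A_l}(\hh\otimes\O)\). So a local generator of the pullback of \(\det\mathcal S_t\) has order at least \(n_l\epsilon_l\) as a section of \(\det\tilde{\mathcal S}_t\). Since \(\deg\tilde{\mathcal S}_t\leq0\), we get
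\begin{equation}\label{eq-upper}
\deg\mathcal S_t\leq-\sum_l\epsilon_l.
\end{equation}

The group \(G_0\) acts on \(\sigma\) by a character, and \(c_l\) acts on \(\sigma_a\) by \(e^{2\pi ia}\). Thus \(\epsilon_l\in\frac1e\zz\). If \(\Pi\) is the Hermitian projection of \(\hh\) onto \(\tilde{\mathcal S}_{x_l(t)}\), then
\[\sum_a a\,\frac{|\sigma_a|^2}{|\sigma|^2}=\tr(\Pi\circ\ad A_l)=0.\]
For the last equality, note that \(\Pi\) commutes with \(G_0\), so we may replace \(A_l\) by the average of its \(G_0\)-conjugates, and this average commutes with \(\hh\). It follows that \(\epsilon_l\geq0\), and that \(\epsilon_l\geq1/e\) unless \(\tilde{\mathcal S}_{x_l(t)}\) is invariant under \(\ad A_l\).

Suppose a fiber of \(\tilde{\mathcal S}\) were invariant under \(\ad A_c\) and trace-orthogonal to \(A_c\), for every generator \(A_c\) of \(\hh\). It would be an ideal whose orthogonal ideal contains all the generators, and so it would be zero. Hence, by equivariance, there is an inertia class for which one of the following holds at each of its indices \(l\notin I\).
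\begin{itemize}
\item Some fiber of \(\tilde{\mathcal S}\) is not invariant under \(\ad A_l\). By Lemma \ref{lem-flat}, we then have \(\epsilon_l\geq1/e\) for general \(t\).
\item All fibers are invariant under \(\ad A_l\), but some fiber is not orthogonal to \(A_l\). Then the fiber of \(\mathcal S_t\) at \(t_l\), in the standard frame, equals \(\tilde{\mathcal S}_{x_l(t)}\). By Lemma \ref{lem-flat}, it is not orthogonal to \(A_l\) for general \(t\). By \eqref{eq-orth}, the quotient \(\mathcal S_t/\mathcal M\) is nonzero at \(t_l\).
\end{itemize}
There are at least \(m-s+1\) such indices. Together with \eqref{eq-upper}, this gives \(\deg\mathcal M\leq-(m-s+1)/e\). Comparing with \eqref{eq-lower}, we find
\[m\leq e\left(s(2h-2)+\tbinom s2\right)+s-1<3er^4,\]
a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{thm-main}\eqref{three}}
Fix \(t\) as in Proposition \ref{prop-nil}, and drop it from the notation. The bundle \(\hh_E\) is self-dual, so it has degree zero. Suppose it were unstable, with maximal destabilizing subbundle \(\uu\). Since \(\mu(\uu)>0\), the multiplication map \(\uu^{\otimes j}\to\End E\) vanishes for large \(j\). By Riemann--Roch, \(\uu\otimes\omega_Y\) has a nonzero section. This is a nilpotent Higgs field in \(\hh_E\otimes\omega_Y\), which is impossible. So \(\hh_E\) is semistable, and it therefore preserves the maximal destabilizing subbundle of \(E\). By Lemma \ref{lem-inv}, \(E\) is semistable.

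Now let \(h\geq2\). Then every nonzero bundle of degree zero acquires a section after twisting by \(\omega_Y\). Recall that the \defi{socle} of a semistable bundle is its largest polystable subbundle of the same slope. The socle \(\mathcal B\) of \(\End E\) is a subalgebra containing the identity, and it is the direct sum of the socles of \(\hh_E\) and \(\hh_E^\perp\).

Suppose \(\hh_E\) were not polystable. The orthogonal complement of its socle in \(\hh_E\) would be a nonzero subbundle of degree zero, and would meet the socle in a nonzero subbundle \(\uu\) of degree zero. Then \(\uu\subset\mathcal B\cap\mathcal B^\perp\), so each local section \(x\) of \(\uu\) satisfies \(\tr(x^j)=0\) for all \(j\geq1\). A nonzero section of \(\uu\otimes\omega_Y\) would again be a nilpotent Higgs field in \(\hh_E\otimes\omega_Y\). Hence \(\hh_E\) is polystable, and so it preserves the socle of \(E\). By Lemma \ref{lem-inv}, \(E\) is polystable.

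Finally, suppose \(E=F\oplus Q\) with both summands nonzero. The projection \(Q^\vee\otimes F\to\hh_E\) is a map of polystable bundles of degree zero, so it splits over its image. After twisting by \(\omega_Y\), it vanishes on global sections, since these are nilpotent Higgs fields. It is therefore zero. This says that \(\hh_E\) is orthogonal to \(Q^\vee\otimes F\), that is, \(\hh_E\) preserves \(F\). This contradicts Lemma \ref{lem-inv}, so \(E\) is stable. \qed

\section{Variations of Hodge structure}\label{sec-hodge}

We now prove Theorem \ref{thm-hodge}. In this section, degrees and semistability are parabolic. We use three known facts about a punctured curve.
\begin{enumerate}
\item[(a)] The local system of a polarizable complex variation of Hodge structure is semisimple, and each of its irreducible summands underlies such a variation \cite[\S1]{del87}.
\item[(b)] If an irreducible local system underlies a polarizable complex variation and its Deligne extension is semistable, then its monodromy is unitary \cite[\S4]{ll}.
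\item[(c)] The local monodromies of a polarizable \(\zz\)-variation are quasi-unipotent \cite{schmid}.
\end{enumerate}

Let \(\vv\) be a semisimple local system of rank \(r\) on \(Y\smallsetminus(\Sigma\cup\{p\})\), with fiber \(V\). Let \(T\) be the local monodromy at \(p\), and let \(N\) be the group generated by its conjugates. Being normal in the monodromy group, \(N\) acts semisimply. Its linear span \(\mathsf A\subset\End V\) is thus a semisimple algebra. The monodromy acts on \(\mathsf A\) by conjugation, giving a local system of algebras. Let \(p\) move in a disc \(\Delta\) disjoint from \(\Sigma\), and let \(\mathcal A\) be the Deligne extension of this local system to \(Y\times\Delta\).

\begin{lem}\label{lem-alg}
If \(h\geq64^{r^2}\), then \(\mathcal A_t\) is semistable for all but countably many \(t\in\Delta\).
\end{lem}

\begin{proof}
The unstable locus is a countable union of closed analytic subsets of \(\Delta\). If it is uncountable, it is all of \(\Delta\). After shrinking, the maximal destabilizing subbundles then form a subbundle \(\uu\subset\mathcal A\), with \(\mu(\uu_t)>0\). Multiplication is flat, so it respects the parabolic structures. Since \(\uu_t\otimes\uu_t\) is semistable of slope greater than \(\mu_{\max}(\mathcal A_t)\), we have \(\uu\cdot\uu=0\).

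The rank of \(\mathcal A\) is at most \(r^2\). By Proposition \ref{prop-key}, a fiber \(\uu_0\subset\mathsf A\) of \(\uu\) away from the punctures is invariant under conjugation by \(N\). Hence \(\mathsf A\uu_0=\uu_0\mathsf A\) is a nonzero two-sided ideal of square zero. This contradicts the semisimplicity of \(\mathsf A\).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-hodge}]
Cover \(Y\smallsetminus\Sigma\) by countably many coordinate discs. For each disc, there are countably many representations of the relevant fundamental group in \(\GL_r(\zz)\). Apply Lemma \ref{lem-alg} to those that are semisimple over \(\cc\), and let \(p\) lie outside the union of the exceptional sets.

Consider a polarizable \(\zz\)-variation of rank \(r\) on \(Y\smallsetminus(\Sigma\cup\{p\})\). By (a) and the choice of \(p\), the bundle \(\mathcal A_p\) is semistable. So are the Deligne extensions of the irreducible summands of its local system. These summands underlie polarizable variations, by (a) applied to \(\End\vv\), and so they are unitary by (b). The monodromy also preserves the lattice \(\mathsf A\cap\End V_\zz\), which spans \(\mathsf A\). It therefore acts on \(\mathsf A\) through a finite group.

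It follows that \(T\) has finitely many conjugates, and that some power of \(T\) is central in \(\mathsf A\). That power is semisimple, so \(T\) has finite order by (c). Thus \(N\) is generated by finitely many elements of finite order, and its abelianization is finite. Moreover, the center of \(N\) has finite index, so \([N,N]\) is finite by Schur's theorem. Hence \(N\) is finite.
\end{proof}

\end{document}
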